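\documentclass[a4paper]{article}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks[1]
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\RR}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dvg}{\operatorname{div}}

\begin{document}

\title{Uniform boundary estimates for the energy-critical heat equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that solutions of the energy-critical heat equation with the Dirichlet condition never blow up on the boundary in finite time. This holds in all dimensions \(n\ge3\) and all bounded \(C^{2,\alpha}\) domains, with no assumption on the sign of the solution or on its blow-up rate. The result follows from an a priori estimate. On a bounded time interval the solution is bounded in a boundary layer, and the bound and the width of the layer depend on the initial datum only through its supremum norm. The proof pairs the time derivative with a dilation centered outside the domain. This produces a boundary flux of favorable sign, which absorbs the remaining terms by quantitative unique continuation.
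\end{abstract}

\noindent\textbf{Keywords}: Energy-critical heat equation, boundary blow-up, sign-changing solutions, a priori estimates.

\smallskip
\noindent\textbf{MSC2020}: 35K58, 35B44, 35B45, 35B33.

\section{Introduction and main results}\label{Sec1}

This paper concerns the Dirichlet problem
\begin{equation}\label{eq1.1}
u_t=\Delta u+|u|^{p-1}u\ \text{ in }\Omega\times(0,T),\qquad
u=0\ \text{ on }\partial\Omega\times(0,T),\qquad p=\frac{n+2}{n-2},
\end{equation}
with \(u(\cdot,0)=u_0\in L^\infty(\Omega)\). Here \(n\ge3\), \(\Omega\subset\RR^n\) is a bounded domain of class \(C^{2,\alpha}\), and \(T\in(0,\infty]\) is the maximal existence time of the classical solution. We set
\[
\beta=\frac1{p-1}=\frac{n-2}4,\qquad e(u)=\frac12|\nabla u|^2-\frac{|u|^{p+1}}{p+1}.
\]
If \(T<\infty\), a point \(a\in\overline\Omega\) is a blow-up point if \(u\) is unbounded in every neighborhood of \((a,T)\). The blow-up is of type I if \((T-t)^\beta\|u(t)\|_\infty\) stays bounded, and of type II otherwise. We answer two questions. Can a blow-up point lie on \(\partial\Omega\)? If not, is the bound near \(\partial\Omega\) uniform over bounded sets of initial data?

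Friedman and McLeod \cite{FM} excluded boundary blow-up for nonnegative solutions in convex domains by the method of moving planes. A second approach, due to Giga and Kohn \cite{GK85,GK87,GK89}, uses a weighted energy in similarity variables and relies on the type I bound. For non-convex domains it was developed in \cite{Poon,IM,FI}. Blatt and Struwe \cite{BS} and Miura, Takahashi, and Zhanpeisov \cite{MTZ} proved that the weighted energy is quasi-monotone without convexity, and the latter authors deduced the type I bound for all subcritical exponents.

At the critical exponent the type I bound fails. Filippas, Herrero, and Vel\'azquez \cite{FHV} predicted sign-changing type II solutions for \(3\le n\le6\), and these were constructed in \cite{Schweyer,dPMW5,dPMWZZ,Harada}. Wang and Wei \cite{WW} proved that, for \(n\ge7\) and \(u_0\ge0\), blow-up is of type I in the interior of \(\Omega\). They note in \cite[Section 1.3]{WW} that boundary blow-up is believed not to occur, but that this is known only in special cases such as convex domains. The answer is sensitive to the exponent. For \(n\ge7\) and the power \((n+1)/(n-3)\), del Pino, Musso, and Wei \cite{dPMW} found positive solutions that blow up on the boundary of a non-convex domain.

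Our main result settles both questions for \eqref{eq1.1}.

\begin{theorem}\label{Thm1.1}
Let \(n\ge3\) and let \(\Omega\subset\RR^n\) be a bounded \(C^{2,\alpha}\) domain. For all \(M,T_0>0\) there exist \(d_0,C_0>0\), depending only on \(\Omega,M,T_0\), such that every solution of \eqref{eq1.1} with \(\|u_0\|_\infty\le M\) satisfies
\begin{equation}\label{eq1.2}
|u(x,t)|\le C_0\qquad\text{whenever }\dist(x,\partial\Omega)<d_0\text{ and }0<t<\min\{T,T_0\}.
\end{equation}
\end{theorem}

\begin{corollary}\label{Cor1.2}
If \(T<\infty\), the set of blow-up points is a compact subset of \(\Omega\). If moreover \(n\ge7\) and \(u_0\ge0\), the blow-up is of type I on all of \(\Omega\).
\end{corollary}

For sign-changing solutions, we know of no earlier proof of the first assertion even in a ball. The second assertion removes the convexity assumption from the global estimate of \cite{WW}.

The uniformity in Theorem~\ref{Thm1.1} does not follow from Corollary~\ref{Cor1.2} by continuous dependence, because a sequence of classical solutions may outlive its limit. It therefore gives information beyond the first singular time.

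\begin{corollary}\label{Cor1.3}
Let \(u_j\) be classical solutions on \((0,T_0)\), where \(T_0<\infty\), with uniformly bounded initial data. If \(u_j\to u\) almost everywhere, then \(u\) is a classical solution in \(\{x\in\overline\Omega:\dist(x,\partial\Omega)<d_0\}\times(0,T_0)\) for some \(d_0>0\).
\end{corollary}

This applies, for example, to the borderline weak solutions of Ni, Sacks, and Tavantzis \cite{NST}. Our constants depend on \(T_0\), and we make no claim about concentration at the boundary as \(t\to\infty\).

One step of the proof resembles the signed dilation pairing of Wei, Yan, and Yang \cite{WYY}. In their work on the critical equation in hyperbolic space, the residual of a bubble configuration is tested against the dilation direction. The pairing has a sign, uniformly in the positions of the centers, and the other terms are absorbed into it. Here \(u_t\) plays the role of the residual.

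Suppose that energy concentrates at \(0\in\partial\Omega\), and let \(e_n\) be the inner normal there. We rescale so that the outermost concentration is at distance about one from the origin, and we center the dilation at the exterior point \(-e_n\). The pairing then controls the time derivative of a moment \(\cV\) of the energy with weight \(|x|^2+2x_n\). Up to a cutoff error,
\begin{equation}\label{eq1.3}
\cV'\ge\frac12\int_{\partial\Omega}u_\nu^2-C\int(1+|x|^2)u_t^2.
\end{equation}
The moment is initially positive, and it must become small if the energy is to reach the origin. The identity behind \eqref{eq1.3} is exact, so we need no information on the number, shapes, or relative positions of the bubbles.

The main difficulty is the last term in \eqref{eq1.3}, since only the unweighted integral of \(u_t^2\) is known to be small. The expected far field of a cluster near the boundary is the dipole \(x_n|x|^{-n}\). Its square is integrable at infinity against \(|x|^2\) only if \(n\ge5\). In dimensions three and four, the loss must thus be paid for by the boundary flux. For sign-changing solutions there is no Hopf lemma to compare the far field with the flux, and cancellation inside the cluster can make the flux very small. We use unique continuation from the boundary instead. It bounds a solution of the linear exterior problem by its flux, up to a remainder that decays like a high power of the radius. We apply this bound to time differences of \(u\), so that the remainder is controlled by the dissipation. One argument then covers all \(n\ge3\).

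Several tools have well-known sources. The estimates of Section~\ref{Sec2.1} are versions of those in \cite{GK87,GK89,CDZ,BS,MTZ}, and we prove them in the uniform form that we need. Identity \eqref{eq2.11} is a form of the Pohozaev identity of Giga and Kohn \cite{GK85,GK87}. The repulsion of bubbles by a Dirichlet boundary is familiar from the elliptic theory \cite{Rey}. Localized energies and second moments have been used to locate concentration for the harmonic map flow \cite{Topping} and for chemotaxis \cite{Suzuki}. The iteration over annuli in Section~\ref{Sec3} is in the spirit of Simon \cite{Simon}.

Section~\ref{Sec2} contains the weighted energy estimates, and Section~\ref{Sec3} the linear exterior estimate. Section~\ref{Sec4} shows that a cluster cannot collapse to a boundary point. Section~\ref{Sec5} selects the scale of the cluster and proves the main results.

Functions are extended by zero outside the domain, and \(\nu\) is the outer unit normal. For a vector field \(X\), we write \(DX(\xi,\xi)=\sum\partial_iX_j\,\xi_i\xi_j\). The phrase \emph{local estimates} refers to the following standard fact \cite{Lieberman}. Let \(v\) vanish on the boundary and satisfy \(|v_t-\Delta v|\le Cr^{-2}|v|\) in a backward cylinder of size \(r\), in which the boundary is a graph with second derivatives at most \(C/r\). After scaling to \(r=1\), the \(L^2\) norm of \(v\) controls its \(W^{2,1}_q\) norm, for every \(q<\infty\), in any smaller cylinder with the same top. In particular, it controls H\"older norms of \(v\) and \(\nabla v\). Summation over cylinders gives \(L^2\) bounds for \(r\nabla v\) and \(r^2v_t\) on time intervals of any length. Applied to difference quotients, these estimates show that \(u_t\) belongs to \(W^{2,1}_q\) locally in time, which justifies the differentiations below.

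\section{Weighted energy and boundary concentration}\label{Sec2}

Fix \(M\) and \(T_0\), and let \(\|u_0\|_\infty\le M\). By comparison with the ordinary differential equation, there is \(t_M>0\) such that \(T>3t_M\) and \(|u|\le2M\) for \(t\le3t_M\). Hence \(\|\nabla u(t_M)\|_\infty\le C\). A \emph{center} is a point \((z,\tau)\in\overline\Omega\times[2t_M,T_0]\) with \(\tau<T\). In this section all constants depend only on \(\Omega,M,T_0\). The radius \(r_0\) is small, and may be decreased finitely many times.

\subsection{Quasi-monotonicity and small-energy regularity}\label{Sec2.1}

\begin{lemma}\label{Lem2.1}
For every center \((z,\tau)\),
\[
\int_{t_M}^\tau(\tau-t)^n\int_\Omega\bigl(u_t^2+|\nabla u|^2+u^2+|u|^{p+1}\bigr)\,dx\,dt\le C.
\]
\end{lemma}

\begin{proof}
The energy \(\cE(t)=\int_\Omega e(u)\) satisfies \(\cE'=-\|u_t\|_2^2\) and \(\cE(t_M)\le C\). Testing the equation with \(u\) gives \(\frac2n\int|u|^{p+1}=2\cE+\int uu_t\). By the inequalities of H\"older and Young,
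\begin{equation}\label{eq2.1}
\frac1n\int_\Omega|u|^{p+1}\le2\cE+C\|u_t\|_2^{(p+1)/p}.
\end{equation}
Once \(\cE\) is negative, it follows that \((-\cE)'\ge c(-\cE)^{1+2/n}\). Since \(\cE\) is finite up to time \(\tau\), we obtain \(-\cE(t)\le C(\tau-t)^{-n/2}\). Thus \(\int_{t_M}^t\|u_t\|_2^2\le C(\tau-t)^{-n/2}\), and Fubini's theorem bounds the first term. By \eqref{eq2.1} and \(\cE\le C\), the other three spatial integrals are at most \(C(1+\|u_t\|_2^2)\).
\end{proof}

For a center \((z,\tau)\), set
\[
y=\frac{x-z}{\sqrt{\tau-t}},\qquad s=-\log(\tau-t),\qquad w(y,s)=(\tau-t)^\beta u(x,t),\qquad\rho=e^{-|y|^2/4}.
\]
On \(\Omega_s=e^{s/2}(\Omega-z)\), the function \(w\) solves
\[
w_s=\Delta w-\tfrac12y\cdot\nabla w-\beta w+|w|^{p-1}w.
\]
Put \(\mathfrak e=e(w)+\frac\beta2w^2\), and define
\begin{gather*}
E(s)=\int\mathfrak e\,\rho,\qquad D(s)=\int w_s^2\rho,\qquad
H(s)=\int\bigl(|\nabla w|^2+w^2+|w|^{p+1}\bigr)\rho,\\
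b(s)=e^{-s/2}\int_{\partial\Omega_s}|y|^2w_\nu^2\rho.
\end{gather*}
Integration by parts gives the identity of Giga and Kohn \cite{GK87},
\begin{equation}\label{eq2.2}
E'=-D-\frac14\int_{\partial\Omega_s}(y\cdot\nu)w_\nu^2\rho,
\end{equation}
and, for every \(C^1\) vector field \(X\),
\begin{equation}\label{eq2.3}
\int w_s(X\cdot\nabla w)\rho=\frac12\int_{\partial\Omega_s}(X\cdot\nu)w_\nu^2\rho
-\int DX(\nabla w,\nabla w)\rho+\int\Bigl(\dvg X-\frac{y\cdot X}2\Bigr)\mathfrak e\,\rho.
\end{equation}

\begin{lemma}\label{Lem2.2}
There is \(s_0\) such that, for every center and every \(s_1\ge s_0\),
\begin{equation}\label{eq2.4}
\int_{s_1}^\infty D+\sup_{s\ge s_1}\int_s^{s+1}H\le C\bigl(E(s_1)_++e^{-s_1}\bigr).
\end{equation}
Moreover,
\begin{equation}\label{eq2.5}
\int_{s_0}^\infty(D+b)+\sup_{s\ge s_0}\int_s^{s+1}H\le C.
\end{equation}
In particular, for \(r\le r_0\),
\begin{equation}\label{eq2.6}
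\int_{\tau-3r^2}^{\tau-r^2}\int_{B_r(z)}\bigl(|\nabla u|^2+r^{-2}u^2\bigr)\le Cr^2.
\end{equation}
\end{lemma}

\begin{proof}
Fix \(\theta\in(2,p+1)\). Testing the equation with \(w\rho\) gives
\[
\theta E+\int ww_s\rho=\Bigl(\frac\theta2-1\Bigr)\int(|\nabla w|^2+\beta w^2)\rho+\Bigl(1-\frac\theta{p+1}\Bigr)\int|w|^{p+1}\rho\ge cH.
\]
Hence, for some positive \(C_1,C_2\),
\begin{equation}\label{eq2.7}
H\le C_1E+C_2D.
\end{equation}

Next consider the tail
\[
g(s)=\int_{|y|>s}(1+|y|)^3\bigl(w_s^2+|\nabla w|^2+w^2+|w|^{p+1}\bigr)\rho.
\]
In the original variables, \(g(s)\) is at most \(Ce^{Cs-s^2/4}\) times the spatial integral in Lemma~\ref{Lem2.1}. Since \(ds=e^sdt\), that lemma gives \(\int_s^\infty g\le Ce^{-s}\) for \(s\ge-\log t_M\).

Let \(\bar\nu\in C^1(\overline\Omega)\) extend the normal, and take \(X=|y|^2\bar\nu(z+e^{-s/2}y)\) in \eqref{eq2.3}. Splitting the bulk integrals at \(|y|=s\), we find, for large \(s\),
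\begin{equation}\label{eq2.8}
b\le Cs^3e^{-s/2}(D+H)+Cg.
\end{equation}
The exterior ball condition gives \((x-z)\cdot\nu(x)\ge-C|x-z|^2\) for \(x\in\partial\Omega\) and \(z\in\overline\Omega\). Thus \eqref{eq2.2} implies \(E'\le-D+Cb\). By \eqref{eq2.7} and \eqref{eq2.8}, there are \(C_3\) and \(s_0\) such that
\[
E'\le-\tfrac12D+C_3s^3e^{-s/2}E+Cg\qquad(s\ge s_0).
\]
We may assume that \(\mu(s)=\exp(C_3\int_s^\infty\sigma^3e^{-\sigma/2}d\sigma)\) lies in \([1,2]\) for \(s\ge s_0\). Then \((\mu E)'\le-\frac12D+Cg\), and so
\[
\mu(s)E(s)+\frac12\int_{s_1}^sD\le2E(s_1)_++Ce^{-s_1}\qquad(s\ge s_1).
\]
Because \(\tau<T\), we have \(E(s)\to0\) as \(s\to\infty\). This bounds \(\int_{s_1}^\infty D\) and \(\sup_{s\ge s_1}E(s)\), and \eqref{eq2.7} yields \eqref{eq2.4}.

By Lemma~\ref{Lem2.1}, there is \(s_1\in[s_0,s_0+1]\) with \(E(s_1)\le C\). After replacing \(s_0\) by \(s_0+1\), we obtain \eqref{eq2.5} from \eqref{eq2.4} and \eqref{eq2.8}. Estimate \eqref{eq2.6} is the bound for \(H\) in the original variables.
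\end{proof}

\begin{lemma}\label{Lem2.3}
There are \(K\ge2\) and \(\eps_0>0\) with the following property. If \((x_0,t_0)\) is a center, \(t_0\ge\frac52t_M\), \(r\le r_0\), and
\[
\int_{t_0-3r^2}^{t_0-2r^2}\int_{B_{Kr}(x_0)}\bigl(|\nabla u|^2+r^{-2}u^2\bigr)\le\eps_0r^2,
\]
then \(|u|\le r^{-2\beta}\) in \(B_{r/2}(x_0)\times[t_0-r^2/4,t_0]\).
\end{lemma}

\begin{proof}
Let \(Q=(\overline\Omega\cap\overline{B_r(x_0)})\times[t_0-r^2,t_0]\), and take a center \((z,\tau)\in Q\). For \(t_0-3r^2\le t\le t_0-2r^2\) we have \(r^2\le\tau-t\le3r^2\), and hence
\[
E\le C\int\bigl(|\nabla u|^2+r^{-2}u^2\bigr)e^{-|x-z|^2/(12r^2)}\,dx.
\]
Average over these times. The ball \(B_{Kr}(x_0)\) contributes at most \(C\eps_0\). Its complement contributes at most \(C/K\), by \eqref{eq2.6} and a covering with balls of radius \(r\). Therefore \eqref{eq2.4} gives
\begin{equation}\label{eq2.9}
\int_s^{s+1}H\le C(\eps_0+K^{-1}+r_0^2)\qquad\text{whenever }e^{-s}\le r^2.
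\end{equation}

Put \(\sigma(x,t)=r-\max\{|x-x_0|,\sqrt{t_0-t}\}\). Let \((z,\tau)\) maximize \(\sigma^{2\beta}|u|\) on \(Q\), and set \(m=|u(z,\tau)|\). If the conclusion fails, then \(\lambda=\frac14m^{-1/(2\beta)}\) satisfies \(\lambda\le\sigma(z,\tau)/2\). Thus \(|u|\le2^{2\beta}m\) and \(|u|^{p-1}\le C\lambda^{-2}\) in \(B_\lambda(z)\times[\tau-\lambda^2,\tau]\). The local estimates give \(|u|\ge m/2\) in \(B_{c\lambda}(z)\times[\tau-c^2\lambda^2,\tau]\). For this center and \(e^{-s}=c^2\lambda^2\), the left side of \eqref{eq2.9} is then bounded below by a fixed positive constant. This is impossible if \(K\) is large and \(\eps_0,r_0\) are small.
\end{proof}

\subsection{Dilation pairing in similarity variables}\label{Sec2.2}

Let \(0\in\partial\Omega\), with inner normal \(e_n\). For \(r\le2r_0\), the set \(\Omega\cap\partial B_r\) lies in the cap \(\{x_n>-r/2\}\). The Poincar\'e inequality on this cap gives
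\begin{equation}\label{eq2.10}
\int_{\partial B_r}u^2\le Cr^2\int_{\partial B_r}|\nabla u|^2.
\end{equation}
For a center \((0,\tau)\), and with \(K\) from Lemma~\ref{Lem2.3}, define
\begin{gather*}
\cD(t)=\int_{|x|<K\sqrt{\tau-t}}\Bigl(u_t^2+\frac{u^2+|x|^2|\nabla u|^2}{(\tau-t)^2}\Bigr)dx,\\
\cA(r,t)=r^{-2}\int_{t-r^2}^t\int_{r/2<|x|<2r}|\nabla u|^2.
\end{gather*}
Both \(\cD\,dt\) and \(\cA\) are invariant under the scaling of the equation.

\begin{proposition}\label{Prop2.4}
For every center \((0,\tau)\), we have \(\int_{\tau-r_0^2}^\tau\cD\,dt\le C\).
\end{proposition}

\begin{proof}
Put \(q=n-|y|^2/2\), so that \(\Delta q-\frac12y\cdot\nabla q=-q\). Take \(X=y\) in \eqref{eq2.3}, and add the identity obtained by testing the equation with \(qw\rho/(p+1)\). The terms with \(|w|^{p+1}\) cancel, and so do those with \(w^2\), because \(\beta(p-1)=1\). Since \(\frac12-\frac1{p+1}=\frac1n\), we are left with
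\begin{equation}\label{eq2.11}
\frac1{2n}\int|y|^2|\nabla w|^2\rho=-\int w_s\Bigl(y\cdot\nabla w+\frac{qw}{p+1}\Bigr)\rho+\frac12\int_{\partial\Omega_s}(y\cdot\nu)w_\nu^2\rho.
\end{equation}
The last term is at most \(Cb\), since \(|x\cdot\nu|\le C|x|^2\) on \(\partial\Omega\). Integrating \(w^2\dvg(|y|^2y\rho)\) by parts gives
\[
\frac12\int|y|^4w^2\rho\le(n+2)\int|y|^2w^2\rho+2\int|y|^3|w||\nabla w|\rho.
\]
Together with \eqref{eq2.10} on a fixed ball in the variable \(y\), this shows that, for large \(s\),
\[
\int(1+|y|^4)w^2\rho\le C\int|y|^2|\nabla w|^2\rho.
\]
Applying the Cauchy--Schwarz inequality in \eqref{eq2.11}, we conclude that
\[
\int\bigl(|y|^2|\nabla w|^2+w^2\bigr)\rho\le C(D+b).
\]
Finally, \((\tau-t)^{\beta+1}u_t=w_s+\frac12y\cdot\nabla w+\beta w\). Hence \(\cD\,dt\le C(D+b)\,ds\), and \eqref{eq2.5} applies.
\end{proof}

\begin{lemma}\label{Lem2.5}
For every \(\delta>0\) there is \(\eps>0\) with the following property. If \((x,t)\) is a center, \(t\ge\frac52t_M\), \(0<|x|\le r_0\), and \(\cA(|x|,t)\le\eps\), then \(p|u(x,t)|^{p-1}\le\delta|x|^{-2}\).
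\end{lemma}

\begin{proof}
Let \(r=|x|\). By \eqref{eq2.10}, the integral of \(r^{-4}u^2\) over the region defining \(\cA(r,t)\) is at most \(C\eps\). For small \(\eps\), Lemma~\ref{Lem2.3} applies at \((x,t)\) with radius \(r/(2K)\). It gives \(|u|^{p-1}\le Cr^{-2}\) in a backward cylinder of size \(cr\). The local estimates then yield \(|u(x,t)|\le C\eps^{1/2}r^{-2\beta}\).
\end{proof}

\section{Boundary flux and exterior estimates}\label{Sec3}

A domain \(G\) with \(0\in\partial G\) is called \emph{\((\delta,P)\)-flat} if it coincides in \(B_P\) with \(\{x_n>\gamma(x')\}\), where \(\gamma\in C^2\), \(\gamma(0)=0\), \(\nabla\gamma(0)=0\), and \(|D^2\gamma|\le\delta/P\). It is then also \((\delta,P')\)-flat for \(P'\le P\). We write
\[
A(r_1,r_2)=G\cap\{r_1<|x|<r_2\},\qquad\Gamma(r_1,r_2)=\partial G\cap\{r_1<|x|<r_2\}.
\]
For an interval \(I=[t_-,t_+]\), set \(I[h]=[t_--h,t_+]\). In this section \(v\) belongs to \(W^{2,1}_q\) for every \(q<\infty\) and satisfies
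\begin{equation}\label{eq3.1}
|v_t-\Delta v|\le\delta|x|^{-2}|v|,\qquad v=0\ \text{ on }\partial G.
\end{equation}

\begin{lemma}\label{Lem3.1}
For every \(\eta>0\) there are \(\delta,C_\eta>0\) with the following property. If \(G\) is \((\delta,4\sigma)\)-flat, \(|I|\ge\sigma^2\), and \eqref{eq3.1} holds in \(A(\sigma/2,4\sigma)\times I[\sigma^2]\), then
\[
\int_I\int_{A(\sigma,2\sigma)}v^2\le C_\eta\sigma^3\int_{I[\sigma^2]}\int_{\Gamma(\sigma/2,4\sigma)}v_\nu^2+\eta\int_{I[\sigma^2]}\int_{A(\sigma/2,4\sigma)}v^2.
\]
\end{lemma}

\begin{proof}
By scaling, and by covering \(I\) with unit subintervals of bounded overlap, we may assume that \(\sigma=1\) and \(I=[-1,0]\). Suppose that the inequality fails for \(v_k\) and \(G_k\), with \(\delta=1/k\) and \(C_\eta=k\). Normalize its left side to be one. Then \(v_k\) is bounded in \(L^2\) on the larger region, and its flux tends to zero.

Flatten \(\partial G_k\) by \(x\mapsto(x',x_n-\gamma_k(x'))\). These maps tend to the identity in \(C^2\). By the local estimates, a subsequence of \(v_k\) and \(\nabla v_k\) converges locally uniformly on \(\{x_n\ge0,\ 1/2<|x|<4\}\times(-2,0]\). The limit \(v\) is nonzero and caloric, and \(v=\partial_nv=0\) on \(\{x_n=0\}\). Its extension by zero is caloric in the full annulus, hence analytic in \(x\). It vanishes for \(x_n<0\), so it vanishes identically. This is a contradiction.
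\end{proof}

\begin{proposition}\label{Prop3.2}
There are \(\delta\in(0,1/64]\) and \(\bar r,C>0\), depending only on \(n\), with the following property. Let \(r\ge\bar r\), let \(G\) be \((\delta,r^8)\)-flat, let \(I\) be any compact interval, and let \eqref{eq3.1} hold in \(A(1,r^8)\times I[r^{16}]\). Then
\begin{equation}\label{eq3.2}
\int_I\int_{A(r/2,16r)}v^2\le Cr^{3/2}\int_{I[r^{16}]}\int_{\Gamma(1,r/2)}v_\nu^2+Cr^{-31}\int_{I[r^{16}]}\int_{A(1,r^8)}v^2.
\end{equation}
\end{proposition}

\begin{proof}
Put \(P=r^8\), \(\sigma=r^{1/4}\), and \(I'=I[P^2/2]\). Let \(\Phi\) and \(Y\) denote the first and second integrals on the right of \eqref{eq3.2}. We first bound \(v\) at radius \(\sigma\) by its flux, and then transport this bound to radius \(r\).

Let \(m=\lfloor\log_2\sigma\rfloor\). For \(0\le i\le m\), set
\[
I_i=I'\Bigl[\sum_{0\le k<i}4^k\sigma^2\Bigr],\qquad F_i=\int_{I_i}\int_{A(2^{-i}\sigma,2^{i+1}\sigma)}v^2.
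\]
These annuli lie in \(A(1,2\sqrt r)\), and \(I_i\subset I'[r]\subset I[r^{16}]\). Apply Lemma~\ref{Lem3.1} at the radii \(2^k\sigma\), \(|k|\le i\), and add the results. This gives
\[
F_i\le3C_\eta8^i\sigma^3\Phi+3\eta F_{i+1}\qquad(0\le i<m).
\]
Choose \(3\eta=2^{-128}\), and let \(\delta\) be at most the corresponding constant of Lemma~\ref{Lem3.1}. Since \(2^{-m}\le2/\sigma\), iteration yields
\begin{equation}\label{eq3.3}
\int_{I'}\int_{A(\sigma,2\sigma)}v^2\le C\sigma^3\Phi+Cr^{-32}Y.
\end{equation}

For the second step we use the weight
\[
\omega(x)=\min\bigl\{|x|/r,\ (|x|/r)^{-5/2}\bigr\}.
\]
The quotient \(|x|^2\Delta\omega/(2\omega)\) equals \(\frac{n-1}2\) for \(|x|<r\) and \(\frac54(\frac92-n)\) for \(|x|>r\). The singular part of \(\Delta\omega\) on \(|x|=r\) is negative. Since \(n\ge3\), it follows that
\[
\tfrac12\Delta\omega\le\tfrac{15}{16}(n-1)|x|^{-2}\omega
\]
in the sense of measures. On each sphere in \(B_P\), the domain \(G\) lies in the cap \(\{x_n>-\delta|x|\}\). The first Dirichlet eigenvalue of this cap on the unit sphere tends to \(n-1\) as \(\delta\to0\). We decrease \(\delta\) so that it is at least \(\frac{31}{32}(n-1)\). Then every Lipschitz function \(V\) that vanishes outside \(A(1,P)\) satisfies
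\begin{equation}\label{eq3.4}
\int\omega|\nabla V|^2-\frac12\int V^2\Delta\omega\ge\frac1{16}\int\omega\frac{V^2}{|x|^2}.
\end{equation}

Let \(\phi=\phi_1(|x|)\zeta(t)^2\). Here \(\phi_1\) is a standard cutoff that equals one on \([2\sigma,P/2]\) and vanishes outside \([\sigma,P]\). The function \(\zeta\) increases from zero at the left end of \(I'\) to one on \(I\), with \(\zeta'\le CP^{-2}\). For \(V=\phi v\), integration by parts gives
\begin{multline*}
\frac12\frac d{dt}\int\omega V^2+\int\omega|\nabla V|^2-\frac12\int V^2\Delta\omega\\
=\int\omega\phi^2v(v_t-\Delta v)+\int\bigl(\omega|\nabla\phi|^2+\phi\nabla\phi\cdot\nabla\omega+\omega\phi\phi_t\bigr)v^2.
\end{multline*}
The first term on the right is absorbed by \eqref{eq3.4}, since \(\delta\le1/64\). Young's inequality gives
\[
\phi\phi_t\le\tfrac1{64}\phi^2|x|^{-2}+C\phi_1^2|x|^6P^{-8},
\]
and \(|x|^6\omega\) is increasing in \(|x|\). Thus the remaining coefficient of \(v^2\) is at most \(C(r\sigma)^{-1}\) on \(A(\sigma,2\sigma)\), plus a term bounded by \(C(r/P)^{5/2}P^{-2}\) on \(A(1,P)\). Integrating over \(I'\) and multiplying by \(r^2\), we obtain
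\[
\int_I\int_{A(r/2,16r)}v^2\le C\frac r\sigma\int_{I'}\int_{A(\sigma,2\sigma)}v^2+C\Bigl(\frac rP\Bigr)^{9/2}Y.
\]
Now insert \eqref{eq3.3}, and note that \(r\sigma^2=r^{3/2}\) and \((r/P)^{9/2}\le r^{-31}\).
\end{proof}

From now on, \(\delta\) denotes the constant of Proposition~\ref{Prop3.2}.

\section{Signed dilation pairing and boundary repulsion}\label{Sec4}

In this section \(u\) is a classical solution of the equation in \eqref{eq1.1} on a domain \(G\), with \(u=0\) on \(\partial G\). Constants depend only on \(n\), unless a subscript shows otherwise.

\subsection{The energy moment}\label{Sec4.1}

For a compactly supported vector field \(X\), the unweighted form of \eqref{eq2.3} is
\begin{equation}\label{eq4.1}
\int u_t\,X\cdot\nabla u=\frac12\int_{\partial G}(X\cdot\nu)u_\nu^2-\int DX(\nabla u,\nabla u)+\int e(u)\dvg X.
\end{equation}
Fix a smooth nonincreasing function \(\chi\) with \(\chi=1\) on \([0,2]\) and \(\chi=0\) on \([3,\infty)\). For \(R\ge1\), define
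\[
\psi_R(x)=(|x|^2+2x_n)\,\chi\Bigl(\frac{|x-Re_n|}R\Bigr),\qquad
\cV_R(t)=\int\psi_Re(u)-\frac1{2(p+1)}\int\Delta\psi_R\,u^2.
\]
The cutoff equals one on \(B_R\) and vanishes outside \(B_{4R}\). We center it at the interior point \(Re_n\) so that its normal derivative also has the favorable sign.

\begin{lemma}\label{Lem4.1}
Write \(\psi=\psi_R\). Then
\begin{align}
\cV_R&=\frac1n\int\psi|\nabla u|^2-\frac1{p+1}\int\psi uu_t,\label{eq4.2}\\
\cV_R'&=-\int\psi u_t^2-\int u_t\Bigl(\nabla\psi\cdot\nabla u+\frac{\Delta\psi}{p+1}u\Bigr).\label{eq4.3}
\end{align}
Suppose that, in \(B_{4R}\), the domain \(G\) lies above a graph \(\gamma\) as in Section~\ref{Sec3}, and that \(R^2\|D^2\gamma\|_\infty\) is sufficiently small. Then \(\psi\ge0\) in \(G\), \(\psi\ge|x|^2/2\) in \(G\cap B_R\), and
\begin{equation}\label{eq4.4}
\cV_R'\ge\frac12\int_{\Gamma(0,R)}u_\nu^2-C\int_{B_{4R}}(1+|x|^2)u_t^2-C\int_{A(R,4R)}\bigl(|\nabla u|^2+R^{-2}u^2\bigr).
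\end{equation}
\end{lemma}

\begin{proof}
Testing the equation with \(\psi u\) gives \eqref{eq4.2}, and differentiation gives \eqref{eq4.3}. On \(B_R\), the expression in parentheses in \eqref{eq4.3} equals
\[
2\Bigl((x+e_n)\cdot\nabla u+\frac{n-2}2u\Bigr),
\]
which is twice the generator of dilations about \(-e_n\). Take \(X=\nabla\psi\) in \eqref{eq4.1}, and test the equation with \(u\Delta\psi/(p+1)\). The nonlinear terms cancel in the sum, so
\begin{equation}\label{eq4.5}
\cV_R'=-\int\psi u_t^2-\frac12\int_{\partial G}\psi_\nu u_\nu^2
+\int\Bigl(D^2\psi(\nabla u,\nabla u)-\frac{\Delta\psi}n|\nabla u|^2\Bigr)-\frac1{2(p+1)}\int\Delta^2\psi\,u^2.
\end{equation}
The last two integrands vanish on \(B_R\). On \(A(R,4R)\) we have \(|D^2\psi|\le C\) and \(|\Delta^2\psi|\le CR^{-2}\).

Let \(\kappa=\|D^2\gamma\|_\infty\). In \(\overline G\cap B_{4R}\) we have \(2x_n\ge-\kappa|x|^2\), which gives the lower bounds for \(\psi\). On \(\partial G\cap B_{4R}\) we have \(|x\cdot\nu|\le C\kappa R^2\) and \(e_n\cdot\nu\le-3/4\). Hence
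\[
\partial_\nu(|x|^2+2x_n)=2(x+e_n)\cdot\nu\le-1,\qquad(x-Re_n)\cdot\nu>0.
\]
Since \(\chi'\le0\), it follows that \(\psi_\nu\le0\) on \(\partial G\) and \(\psi_\nu\le-1\) on \(\Gamma(0,R)\). Thus \eqref{eq4.5} implies \eqref{eq4.4}.
\end{proof}

\subsection{Exclusion of collapse}\label{Sec4.2}

The next proposition describes a cluster of unit size that collapses to the origin at time \(S_k\), with small dissipation. It asserts that this cannot happen.

\begin{proposition}\label{Prop4.2}
Let \(\eps,\Lambda>0\). There is no sequence of numbers \(S_k\to\infty\) and solutions \(u_k\) on \(G_k\times[-1/4,S_k-1]\) with the following properties.
\begin{enumerate}
\item[\textup{(a)}] \(G_k\) is a \(C^{2,\alpha}\) domain that is \((\delta_k,\sqrt{S_k})\)-flat, where \(\delta_k\to0\).
\item[\textup{(b)}] \(p|u_k|^{p-1}\le\delta|x|^{-2}\) for \(0\le t\le S_k-1\) and \(1<|x|<\sqrt{S_k-t}\).
\item[\textup{(c)}] \(\displaystyle\int_{-1/4}^{S_k-1}\int_{|x|<\sqrt{S_k-t}}\Bigl((\partial_tu_k)^2+\frac{u_k^2+|x|^2|\nabla u_k|^2}{(S_k-t)^2}\Bigr)\to0\).
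\item[\textup{(d)}] \(\int_I\int_{B_1(z)}(|\nabla u_k|^2+u_k^2)\le\Lambda\) for all \(z\) and all unit intervals \(I\subset[-1/4,S_k-1]\).
\item[\textup{(e)}] \(\int_{-1/4}^0\int_{A(1/4,1)}|\nabla u_k|^2\ge\eps/4\).
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that such a sequence exists, and drop the index \(k\). Let \(N\) be a large power of two, to be fixed in terms of \(n\) and \(\eps\). The symbol \(o(1)\) refers to the limit \(k\to\infty\) with \(N\) fixed. Define
\[
R(t)=\tfrac12\min\{t,S-t\}^{1/16},\qquad J_r=\{t:R(t)\ge r\}=[(2r)^{16},S-(2r)^{16}],
\]
and put \(L=(2N)^{16}\), so that \(J_N=[L,S-L]\). By (a), Lemma~\ref{Lem4.1} applies to every \(R\le S^{1/16}\) when \(k\) is large. Set
\begin{gather*}
\cB=\int_{J_N}\int_{\Gamma(1,R(t))}u_\nu^2,\qquad
\cB^*=\int_{J_{N/2}}\int_{\Gamma(1,R(t))}u_\nu^2,\\
a=\int_0^{S-1}\int_{|x|<\sqrt{S-t}}u_t^2.
\end{gather*}
By (c), \(a=o(1)\).

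\medskip
\noindent\emph{Step 1: the two ends.} We claim that
\begin{equation}\label{eq4.6}
\cV_N(L)\ge\frac\eps{32n}-o(1),\qquad\cV_N(S-L)=o(1),\qquad\cB^*\le\cB+o(1).
\end{equation}
Let \(W_-=[-1/4,L]\) and \(W_+=[S-L,S-N^{16}]\). These intervals have bounded length, and \(B_{4N}\times W_\pm\) lies in the region of integration in (c). By (c), (d), and \eqref{eq4.3},
\[
\int_{W_\pm}|\cV_N'|+\int_{W_\pm}\int\psi_N|uu_t|=o(1).
\]
By \eqref{eq4.2} and (e), the average of \(\cV_N\) over \([-1/4,0]\) is at least \(\eps/(32n)-o(1)\). This proves the first claim. Since \(|\psi_N|\le C_N|x|\), properties (c) and (d) also give
\[
\int_{W_+}\int\psi_N|\nabla u|^2\le C_N\Bigl(\int_{W_+}\int_{B_{4N}}|x|^2|\nabla u|^2\Bigr)^{1/2}\Bigl(\int_{W_+}\int_{B_{4N}}|\nabla u|^2\Bigr)^{1/2}=o(1).
\]
This proves the second claim.

For the third, take \(X=-\chi(|x|/P)e_n\) in \eqref{eq4.1}, with \(P\ge N\) fixed. For large \(k\), we obtain
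\begin{equation}\label{eq4.7}
\int_{\Gamma(0,N)}u_\nu^2\le C\int_{B_{3P}}|u_t||\nabla u|+\frac CP\int_{A(2P,3P)}\bigl(|\nabla u|^2+|u|^{p+1}\bigr).
\end{equation}
On \(W_+\) choose \(P=N\). By (b), \(|u|^{p+1}\le u^2\) on the annulus, so (c) and (d) show that the time integral of the right side is \(o(1)\). On \([0,L]\), we test the equation with \(u\) times the square of an annular cutoff. Together with (b), this gives
\[
\int_{A(2P,3P)}\bigl(|\nabla u|^2+|u|^{p+1}\bigr)\le C\int_{A(P,4P)}\bigl(P^{-2}u^2+|u|^{p+1}+P^2u_t^2\bigr)\le C+CP^2\int_{B_{4P}}u_t^2.
\]
The integral of \eqref{eq4.7} over \([0,L]\) is therefore at most \(CL/P+o(1)\). As \(P\) is arbitrary, the flux through \(\Gamma(0,N)\) during \([0,L]\) is \(o(1)\). Since \(J_{N/2}\setminus J_N\subset[0,L]\cup W_+\) and \(R\le N\) on this set, \eqref{eq4.6} follows.

\medskip
\noindent\emph{Step 2: the moment inequality.} Consider the Lipschitz function \(t\mapsto\cV_{R(t)}(t)\) on \(J_N\). The derivative \(\partial_R\psi_R\) vanishes outside \(\{R\le|x|\le4R\}\), and
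\[
|\partial_R\psi_R|\le CR,\qquad|\partial_R\Delta\psi_R|\le CR^{-1},\qquad|RR'|\le1.
\]
By (b), \(|u|^{p+1}\le R^{-2}u^2\) on \(A(R,4R)\). Hence the contribution of \(R'\) has the same form as the last term of \eqref{eq4.4}. Integration over \(J_N\) gives
\begin{equation}\label{eq4.8}
\cV_N(S-L)-\cV_N(L)\ge\tfrac12\cB-C(\mathcal I_1+\mathcal I_2),
\end{equation}
where
\[
\mathcal I_1=\int_{J_N}\int_{A(R,4R)}\bigl(|\nabla u|^2+R^{-2}u^2\bigr),\qquad
\mathcal I_2=\int_{J_N}\int_{B_{4R}}(1+|x|^2)u_t^2.
\]

In the next two steps, \(r\ge N\) is a power of two with \(J_r\ne\varnothing\). We have
\[
J_r[3r^{16}]\subset J_{r/2}\subset J_{N/2},\qquad\sqrt{S-t}\ge r^8\ \text{ and }\ R(t)\ge r/2\quad\text{on }J_{r/2}.
\]
Thus \(G\) is \((\delta,r^8)\)-flat, and (b) holds on \(A(1,r^8)\times J_{r/2}\). Moreover, the integral of \(u_\nu^2\) over \(\Gamma(1,r/2)\times J_{r/2}\) is at most \(\cB^*\).

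\medskip
\noindent\emph{Step 3: the cutoff error.} The set \(\{r\le R(t)\le2r\}\) consists of at most two intervals \(I\subset J_r\), each of length at most \(Cr^{16}\). By (b), the function \(u\) satisfies \eqref{eq3.1}, and \(\int_{A(1,r^8)}u^2\le Cr^{16}\) at every time in \(J_{r/2}\). The local estimates and Proposition~\ref{Prop3.2} yield
\[
\int_I\int_{A(r,8r)}\bigl(|\nabla u|^2+r^{-2}u^2\bigr)\le Cr^{-2}\int_{I[r^2]}\int_{A(r/2,16r)}u^2\le Cr^{-1/2}\cB^*+Cr^{-33}r^{32}.
\]
Summing over \(r\), we obtain
\begin{equation}\label{eq4.9}
\mathcal I_1\le CN^{-1/2}\cB^*+CN^{-1}.
\end{equation}

\medskip
\noindent\emph{Step 4: the weighted dissipation.} Set
\[
h=r^{15/8},\qquad v(x,t)=u(x,t)-u(x,t-h).
\]
By (b) and the mean value theorem, \(v\) satisfies \eqref{eq3.1} in \(A(1,r^8)\times J_r[2r^{16}]\). On this time interval, the integral of \(v_\nu^2\) over \(\Gamma(1,r/2)\) is at most \(4\cB^*\). The integral of \(v^2\) over \(A(1,r^8)\) is at most \(h^2a\). Proposition~\ref{Prop3.2} therefore gives
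\begin{equation}\label{eq4.10}
Z^2:=h^{-2}\int_{J_r[r^2]}\int_{A(r/2,16r)}v^2\le Cr^{-9/4}\cB^*+Cr^{-31}a.
\end{equation}

To pass from \(v/h\) to \(u_t\), define, for \(0\le i\le16\),
\[
Q_i=A\bigl(4r-\tfrac{ir}8,\,8r+\tfrac{ir}8\bigr)\times J_r\bigl[\tfrac{ir^2}{16}\bigr],\qquad q_i=\|u_t\|_{L^2(Q_i)}.
\]
The norm \(\|u_t-v/h\|_{L^2(Q_i)}\) is at most \(h\) times the \(L^2\) norm of \(u_{tt}\) on \(Q_i\) extended backward in time by \(h\). For large \(N\), we have \(h\le r^2/32\). The function \(u_t\) also satisfies \eqref{eq3.1}, so the local estimates bound this norm of \(u_{tt}\) by \(Cr^{-2}q_{i+1}\). Hence
\[
q_i\le Z+Cr^{-1/8}q_{i+1}\qquad(0\le i<16).
\]
Since \(q_{16}^2\le a\), iteration gives \(q_0^2\le CZ^2+Cr^{-4}a\). By \eqref{eq4.10},
\[
r^2\int_{J_r}\int_{A(4r,8r)}u_t^2\le Cr^{-1/4}\cB^*+Cr^{-2}a.
\]
If \(4r<|x|<4R(t)\), then \(t\in J_r\). We may therefore sum over \(r\) and add the contribution of \(B_{4N}\) to obtain
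\begin{equation}\label{eq4.11}
\mathcal I_2\le CN^{-1/4}\cB^*+CN^2a.
\end{equation}

\medskip
\noindent\emph{Step 5: absorption.} Combining \eqref{eq4.6}, \eqref{eq4.8}, \eqref{eq4.9}, and \eqref{eq4.11}, we find
\[
\frac\eps{32n}+\Bigl(\frac12-CN^{-1/4}\Bigr)\cB\le\frac CN+o(1),
\]
where \(C\) depends only on \(n\). Fix \(N\) so large that \(CN^{-1/4}\le1/2\) and \(C/N\le\eps/(64n)\). Letting \(k\to\infty\) gives a contradiction.
\end{proof}

\section{Scale selection and the uniform bound}\label{Sec5}

We now apply Proposition~\ref{Prop4.2} at the first time at which the uniform bound fails. The choice of this time keeps the size of the cluster bounded below along a sequence of solutions.

\begin{proof}[Proof of Theorem~\ref{Thm1.1}]
Fix \(M\). Let \(T_*\) be the supremum of those \(T_0\) for which \eqref{eq1.2} holds with some \(d_0\) and \(C_0\). Then \(T_*\ge3t_M\). Suppose that \(T_*<\infty\). We use the constants of Section~\ref{Sec2} for \(T_0=T_*+1\), and we let \(\eps\) be the constant of Lemma~\ref{Lem2.5} for our fixed \(\delta\).

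Since \eqref{eq1.2} fails for \(T_0=T_*+1/j\), there are solutions \(u_j\) with \(\|u_j(0)\|_\infty\le M\), and points \((x_j,\tau_j)\) in their domains of existence, such that
\[
\tau_j<T_*+1/j,\qquad\dist(x_j,\partial\Omega)<1/j,\qquad|u_j(x_j,\tau_j)|>j.
\]
The definition of \(T_*\) forces \(\tau_j\to T_*\). After passing to a subsequence and changing coordinates, we may assume that \(x_j\to0\in\partial\Omega\), with inner normal \(e_n\) at the origin. Let \(\cD_j\) and \(\cA_j\) be the quantities of Section~\ref{Sec2.2} for \(u_j\) and the center \((0,\tau_j)\).

By Proposition~\ref{Prop2.4} and Helly's theorem, along a further subsequence,
\[
\int_{T_*-r_0^2/2}^t\cD_j\longrightarrow\Theta(t)\qquad\text{for every }t\in[T_*-r_0^2/2,T_*),
\]
where \(\Theta\) is bounded and nondecreasing. Let \(\sigma>0\) be small. Choose \(\ell\in(0,\sigma)\) so small that \(\Theta(t)-\Theta(T_*-10\ell^2)<\sigma\) for all \(t<T_*\).

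The bound \eqref{eq1.2} holds for \(T_0=T_*-\ell^2/2\). Hence there is \(r_*\in(0,\ell)\), independent of \(j\), such that
\begin{equation}\label{eq5.1}
p|u_j|^{p-1}\le\delta|x|^{-2}\qquad\text{for }|x|\le r_*\text{ and }t\le T_*-\ell^2.
\end{equation}
Now fix \(j\) so large that \(|\tau_j-T_*|<r_*^2/2\) and
\begin{equation}\label{eq5.2}
\int_{\tau_j-6\ell^2}^{\tau_j-r_*^2}\cD_j<\sigma,\qquad|x_j|<\ell/2,\qquad|u_j(x_j,\tau_j)|>\ell^{-2\beta}.
\end{equation}
We drop the index \(j\) from \(u_j,\tau_j,\cD_j,\cA_j\). Call a pair \((r,t)\) \emph{active} if
\[
0<r^2\le\tau-t\le3\ell^2\qquad\text{and}\qquad\cA(r,t)>\eps.
\]

We claim that some active pair has \(r\ge r_*\). Otherwise, Lemma~\ref{Lem2.5} and \eqref{eq5.1} give \(|u|^{p-1}\le\delta|x|^{-2}\) in \(B_\ell\times W\), where \(W=[\tau-3\ell^2,\tau-2\ell^2]\). Test the equation with \(\phi^2u\), where \(\phi\) is a standard cutoff between \(B_{\ell/2}\) and \(B_\ell\). Since \(\delta\le1/64\), Hardy's inequality absorbs the nonlinear term. Thus, for \(t\in W\),
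\[
\int_{B_{\ell/2}}|\nabla u|^2\le C\int_{B_\ell}\bigl(\ell^{-2}u^2+\ell^2u_t^2\bigr)\le C\ell^2\cD(t).
\]
The definition of \(\cD\) gives the same bound for the integral of \(|\nabla u|^2\) over \(B_{K\ell}\setminus B_{\ell/2}\), and for that of \(\ell^{-2}u^2\) over \(B_{K\ell}\). By \eqref{eq5.2},
\[
\int_W\int_{B_{K\ell}}\bigl(|\nabla u|^2+\ell^{-2}u^2\bigr)\le C\sigma\ell^2.
\]
For small \(\sigma\), Lemma~\ref{Lem2.3} then gives \(|u(x_j,\tau)|\le\ell^{-2\beta}\), contrary to \eqref{eq5.2}. This proves the claim.

Choose an active pair \((r,t_0)\) such that \(r\ge r_*\) and \(d=2r\) is at least the radius of every active pair. Define
\[
\widetilde u(x,t)=d^{2\beta}u(dx,t_0+d^2t),\qquad G=d^{-1}\Omega,\qquad S=\frac{\tau-t_0}{d^2}.
\]
Since \([t_0-r^2,t_0]\subset[\tau-6\ell^2,\tau-r_*^2]\), the definitions of \(\cA\) and \(\cD\) give
\[
\eps<\cA(r,t_0)\le C\frac{(\tau-t_0)^2}{r^4}\int_{t_0-r^2}^{t_0}\cD\le CS^2\sigma.
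\]
Therefore \(S\to\infty\) as \(\sigma\to0\). We check the hypotheses of Proposition~\ref{Prop4.2} along a sequence \(\sigma\to0\).

Since \(d\sqrt S\le\sqrt3\,\ell\), the domain \(G\) is \((C\sigma,\sqrt S)\)-flat, which is (a). No active pair has radius larger than \(d\), so Lemma~\ref{Lem2.5} gives (b). The rescaled interval \([-1/4,S-1]\) corresponds to
\[
[t_0-r^2,\tau-d^2]\subset[\tau-6\ell^2,\tau-r_*^2].
\]
By \eqref{eq5.2} and scale invariance, the integral in (c) is less than \(\sigma\). Estimate \eqref{eq2.6}, with radius \(d/2\) and a finite covering, gives (d) with \(\Lambda\) independent of \(\sigma\). Finally, (e) is the inequality \(\cA(r,t_0)>\eps\).

This contradicts Proposition~\ref{Prop4.2}. Hence \(T_*=\infty\).
\end{proof}

\begin{proof}[Proof of Corollaries~\ref{Cor1.2} and~\ref{Cor1.3}]
The blow-up set is closed. By Theorem~\ref{Thm1.1} with \(T_0=T\), it has distance at least \(d_0\) from \(\partial\Omega\). For \(n\ge7\) and \(u_0\ge0\), \cite[Theorem 1.2]{WW} states that \((T-t)^\beta\|u(t)\|_{L^\infty(\Omega')}\) is bounded for every \(\Omega'\Subset\Omega\). Together with \eqref{eq1.2}, this proves Corollary~\ref{Cor1.2}.

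In Corollary~\ref{Cor1.3}, the solutions \(u_j\) satisfy \eqref{eq1.2} with the same constants. The local estimates and the Schauder estimates bound them in \(C^{2+\alpha,1+\alpha/2}\) on compact subsets of \(\{x\in\overline\Omega:\dist(x,\partial\Omega)<d_0\}\times(0,T_0)\). Their limit is therefore a classical solution there.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{BS} S. Blatt and M. Struwe, Boundary regularity for the supercritical Lane--Emden heat flow, \emph{Calc. Var. Partial Differential Equations} 54 (2015).
\bibitem{CDZ} K.-S. Chou, S.-Z. Du, and G.-F. Zheng, On partial regularity of the borderline solution of semilinear parabolic problems, \emph{Calc. Var. Partial Differential Equations} 30 (2007).
\bibitem{dPMW5} M. del Pino, M. Musso, and J. Wei, Type II blow-up in the 5-dimensional energy critical heat equation, \emph{Acta Math. Sin. (Engl. Ser.)} 35 (2019).
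\bibitem{dPMW} M. del Pino, M. Musso, and J. Wei, Geometry driven type II higher dimensional blow-up for the critical heat equation, \emph{J. Funct. Anal.} 280 (2021); arXiv:1710.11461.
\bibitem{dPMWZZ} M. del Pino, M. Musso, J. Wei, Q. Zhang, and Y. Zhou, Type II finite time blow-up for the three dimensional energy critical heat equation, arXiv:2002.05765.
\bibitem{FHV} S. Filippas, M. A. Herrero, and J. J. L. Vel\'azquez, Fast blow-up mechanisms for sign-changing solutions of a semilinear parabolic equation with critical nonlinearity, \emph{Proc. R. Soc. Lond. A} 456 (2000).
\bibitem{FM} A. Friedman and B. McLeod, Blow-up of positive solutions of semilinear heat equations, \emph{Indiana Univ. Math. J.} 34 (1985).
\bibitem{FI} Y. Fujishima and K. Ishige, Blow-up set for type I blowing up solutions for a semilinear heat equation, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 31 (2014).
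\bibitem{GK85} Y. Giga and R. V. Kohn, Asymptotically self-similar blow-up of semilinear heat equations, \emph{Comm. Pure Appl. Math.} 38 (1985).
\bibitem{GK87} Y. Giga and R. V. Kohn, Characterizing blowup using similarity variables, \emph{Indiana Univ. Math. J.} 36 (1987).
\bibitem{GK89} Y. Giga and R. V. Kohn, Nondegeneracy of blowup for semilinear heat equations, \emph{Comm. Pure Appl. Math.} 42 (1989).
\bibitem{Harada} J. Harada, A type II blowup for the six dimensional energy critical heat equation, \emph{Ann. PDE} 6 (2020).
\bibitem{IM} K. Ishige and N. Mizoguchi, Blow-up behavior for semilinear heat equations with boundary conditions, \emph{Differential Integral Equations} 16 (2003).
\bibitem{Lieberman} G. M. Lieberman, \emph{Second Order Parabolic Differential Equations}, World Scientific, 1996.
\bibitem{MTZ} H. Miura, J. Takahashi, and E. Zhanpeisov, Blow-up rate for the subcritical semilinear heat equation in non-convex domains, arXiv:2510.17229.
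\bibitem{NST} W.-M. Ni, P. E. Sacks, and J. Tavantzis, On the asymptotic behavior of solutions of certain quasilinear parabolic equations, \emph{J. Differential Equations} 54 (1984).
\bibitem{Poon} C.-C. Poon, Blow-up behavior for semilinear heat equations in nonconvex domains, \emph{Differential Integral Equations} 13 (2000).
\bibitem{Rey} O. Rey, The role of the Green's function in a nonlinear elliptic equation involving the critical Sobolev exponent, \emph{J. Funct. Anal.} 89 (1990).
\bibitem{Schweyer} R. Schweyer, Type II blow-up for the four dimensional energy critical semi linear heat equation, \emph{J. Funct. Anal.} 263 (2012).
\bibitem{Simon} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, \emph{Ann. of Math.} 118 (1983).
\bibitem{Suzuki} T. Suzuki, Exclusion of boundary blowup for 2D chemotaxis system provided with Dirichlet boundary condition for the Poisson part, \emph{J. Math. Pures Appl.} 100 (2013).
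\bibitem{Topping} P. Topping, Winding behaviour of finite-time singularities of the harmonic map heat flow, \emph{Math. Z.} 247 (2004).
\bibitem{WW} K. Wang and J. Wei, Refined blowup analysis and nonexistence of Type II blowups for an energy critical nonlinear heat equation, arXiv:2101.07186.
\bibitem{WYY} J. Wei, Z. Yan, and Z. Yang, Sharp stability for mixed bubbles on hyperbolic space, arXiv:2610.15920.
\end{thebibliography}

\end{document}
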